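\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Compactness of anisotropic minimal surfaces in three-manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the compactness theorem of Choi and Schoen from the area functional to all even elliptic parametric functionals with positive Ricci curvature. The main step is an a priori bound for the area of an embedded anisotropic minimal surface in terms of its genus, which does not require evenness.
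\end{abstract}

\section{Introduction}

Let $(N^3,g)$ be a closed Riemannian three-manifold. An \emph{elliptic integrand} is a function $\Phi:T^*N\to[0,\infty)$ which is smooth and positive away from the zero section, is positively homogeneous of degree one on each fibre, and is such that $\Phi^2$ has positive definite fibre Hessian away from the zero section. We call $\Phi$ \emph{even} if $\Phi(x,-p)=\Phi(x,p)$. We identify vectors and covectors using $g$. A surface $\Sigma\subset N$ with unit normal $\nu$ is \emph{$\Phi$-minimal} if it is a critical point of
\begin{align}\label{energy}
\mathcal{A}_\Phi(\Sigma)=\int_\Sigma\Phi(x,\nu)\,dS_g.
\end{align}
If $\Phi$ is even, the choice of $\nu$ is irrelevant and we also allow one-sided surfaces. The integrand $\Phi(x,p)=|p|$ gives the usual minimal surfaces. For the existence theory of closed $\Phi$-minimal surfaces, and for further references, see De Philippis and De Rosa \cite{DD24}.

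\subsection{Area bounds and the theorem of Choi and Schoen}

A basic question about a geometric variational problem is whether its critical points of a given topological type form a compact set. For the area functional one has the following answer.

\begin{known}[\cite{CS85}]\label{CS}
If $\Ric_g>0$, then the space of closed embedded minimal surfaces in $(N^3,g)$ of a fixed topological type is compact in the smooth topology.
\end{known}

The proof starts from an area bound. Choi and Wang \cite{CW83} used Reilly's formula \cite{Rei77} to bound the first Laplace eigenvalue of an embedded minimal surface from below. Together with the upper bound of Yang and Yau \cite{YY80}, this controls the area in terms of the genus. The same scheme has been carried out for free boundary minimal surfaces by Fraser and Li \cite{FL14}, and for weighted area functionals by Cheng, Mejia and Zhou \cite{CMZ14} and by Li and Wei \cite{LW15}. See \cite{Can26} for recent work relating the area, topology and index of minimal surfaces.

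For general integrands, White developed the convergence theory under the assumption that the area is bounded.

\begin{known}[\cite{Whi87}]\label{Wh}
Let $\Phi$ be an even elliptic integrand on $N^3$. Every sequence of closed connected embedded $\Phi$-minimal surfaces with bounded genus and bounded area has a subsequence converging to a smooth closed embedded $\Phi$-minimal surface. The convergence is smooth, with finite multiplicity, outside a finite set.
\end{known}

Comparing these two statements leads to the problem considered here.

\begin{question}
Does Theorem \ref{CS} hold for elliptic integrands? In particular, does a positive curvature condition make the area hypothesis in Theorem \ref{Wh} superfluous?
\end{question}

We know of no earlier answer beyond weighted area functionals, even when $\Phi$ is an arbitrarily small perturbation of the area integrand of the round sphere. The argument of Choi and Wang does not survive such a perturbation. Reilly's formula involves the ordinary mean curvature, and on a $\Phi$-minimal surface this can be comparable to the full second fundamental form. Moreover, the monotonicity formula is essentially special to area \cite{All74}, and the structure theory of Colding and Minicozzi for surfaces without area bounds \cite{CM15} was developed only for minimal surfaces. We answer the question affirmatively, by an argument which needs none of these tools.

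\subsection{Overview of results}

We write $|\Sigma|$ for the $g$-area of $\Sigma$, $A$ for its second fundamental form and $K$ for its Gaussian curvature. For a closed connected surface we set $\gamma(\Sigma)=2-\chi(\Sigma)$, which is twice the genus in the orientable case. Convergence of integrands means smooth convergence on the unit cotangent bundle.

The appropriate curvature is the weighted Ricci curvature $\Ric_\infty$ of Finsler geometry, introduced by Ohta \cite{Oht09}. The dual norm
\begin{align*}
F(x,v)=\sup\{p(v):\Phi(x,p)\leq 1\}
\end{align*}
is a Finsler metric on $N$. Given $v$ with $F(v)=1$, extend it locally to a vector field $V$ whose integral curves are unit speed $F$-geodesics. The fibre Hessian of $\frac12F^2$ at $V$ is a Riemannian metric $g_V$. Writing $dv_g=e^{-f}dv_{g_V}$, we set
\begin{align*}
\Ric_\Phi(v)=\big(\Ric_{g_V}+\nabla^2_{g_V}f\big)(v,v).
\end{align*}
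This is independent of the extension $V$ and depends continuously on finitely many derivatives of $\Phi$; see \cite{Oht09,OS14}. We write $\Ric_\Phi>0$ if it is positive for all such $v$. Our first main result is the following.

\begin{thm}\label{compact}
Let $\Phi$ be an even elliptic integrand on a closed three-manifold $N$ with $\Ric_\Phi>0$. Then the space of closed connected embedded $\Phi$-minimal surfaces of a fixed topological type is compact in the smooth topology. More generally, suppose that:
\begin{enumerate}
\item $\Phi_j$ are even elliptic integrands converging to $\Phi$,
\item $\Sigma_j$ are closed connected embedded $\Phi_j$-minimal surfaces with $\sup_j\gamma(\Sigma_j)<\infty$.
\end{enumerate}
Then a subsequence of $\Sigma_j$ converges smoothly, with multiplicity one, to a closed embedded $\Phi$-minimal surface.
\end{thm}

\begin{rmk}
If $\Phi=|p|$, then $\Ric_\Phi(v)=\Ric_g(v,v)$ and we recover Theorem \ref{CS}. If $\Phi$ is the norm of another Riemannian metric $g_0$ and $dv_g=e^{-f}dv_{g_0}$, then \eqref{energy} is the weighted area $\int_\Sigma e^{-f}dS_{g_0}$, and $\Ric_\Phi$ is given by the Bakry--\'Emery tensor $\Ric_{g_0}+\nabla^2_{g_0}f$. The condition $\Ric_\Phi>0$ is open. Hence Theorem \ref{compact} applies to every even integrand close to the area integrand of a metric with positive Ricci curvature, although no such closeness is assumed in the theorem.
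\end{rmk}

\begin{rmk}
Strict positivity cannot be replaced by $\Ric_\Phi\geq0$. A translation invariant integrand on a flat three-torus has $\Ric_\Phi=0$, and all flat two-tori are $\Phi$-minimal; their areas are unbounded. Embeddedness is also needed, as Lawson's immersed minimal tori in $\mathbb{S}^3$ show \cite{Law70}.
\end{rmk}

Our second main result supplies the area bound behind Theorem \ref{compact}. Here the integrands need not be even.

\begin{thm}\label{area}
Let $\Phi$ be an elliptic integrand on a closed three-manifold $N$ with $\Ric_\Phi>0$. Suppose that:
\begin{enumerate}
\item $\Phi_j$ are elliptic integrands converging to $\Phi$,
\item $\Sigma_j$ are closed connected embedded $\Phi_j$-minimal surfaces with $|\Sigma_j|\to\infty$.
\end{enumerate}
Then
\begin{align}\label{ratio}
\frac{1}{|\Sigma_j|}\int_{\Sigma_j}|A|^2\longrightarrow\infty\qquad\text{and}\qquad\frac{\gamma(\Sigma_j)}{|\Sigma_j|}\longrightarrow\infty.
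\end{align}
In particular, for each $\ep>0$ there is a constant $C_\ep=C_\ep(N,g,\Phi)$ such that every closed connected embedded $\Phi$-minimal surface satisfies
\begin{align}\label{areabound}
|\Sigma|\leq\ep\,\gamma(\Sigma)+C_\ep.
\end{align}
\end{thm}

\begin{rmk}
The constant $C_\ep$ is obtained by contradiction and is not explicit. The proof does not go through an eigenvalue estimate, and we do not know whether the first Laplace eigenvalue of these surfaces has a lower bound independent of the genus.
\end{rmk}

Since the integrand may vary in Theorem \ref{compact}, the uniqueness theorems of Almgren \cite{Alm66} and Brendle \cite{Bre13} have the following anisotropic consequence.

\begin{cor}\label{round}
Let $\mathcal{V}$ be a neighbourhood, in the smooth topology, of the set of equators and Clifford tori in the round sphere $\mathbb{S}^3$. If an even elliptic integrand $\Phi$ is sufficiently close to the area integrand, then every embedded $\Phi$-minimal sphere or torus belongs to $\mathcal{V}$.
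\end{cor}

Section \ref{S2} contains a Poincar\'e inequality for almost stable surfaces, followed by an outline of the argument. Theorem \ref{area} is proved in Section \ref{S31}. Theorem \ref{compact} and Corollary \ref{round} are deduced from it in Section \ref{S32}.

\section{A stability lemma and outline of the proofs}\label{S2}

Throughout, $C$ and $c$ denote positive constants depending only on $(N,g)$ and $\Phi$. They, and the constants $\ep_0,\ep_1$ below, can be chosen uniformly for all integrands in a neighbourhood of $\Phi$. Integrals over surfaces are taken with respect to $g$-area.

Let $D\Phi$ and $D^2\Phi$ denote the fibre derivatives of $\Phi$. Along a surface $\Sigma$, let $\Psi$ be the restriction of $D^2\Phi(x,\nu)$ to $T\Sigma$, so that $c\leq\Psi\leq C$. The first variation of \eqref{energy} in the direction $\varphi\nu$ is $\int_\Sigma H_\Phi\varphi$, where
\begin{align}\label{EL}
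H_\Phi=\Div_g\big(D\Phi(x,\nu)\big)=\tr(\Psi A)+b(x,\nu).
\end{align}
Here $\nu$ is extended arbitrarily as a unit vector field, and $b$ is a smooth function on the unit tangent bundle. For a graph with a prescribed orientation, $H_\Phi=0$ is therefore a quasilinear elliptic equation with smooth coefficients.

In a principal frame the equation reads $\Psi_{11}\kappa_1+\Psi_{22}\kappa_2=-b$. Multiplying by $\kappa_i$ gives $\kappa_1\kappa_2\leq C-c\kappa_i^2$ for $i=1,2$. Thus $K\leq C-c|A|^2$ by the Gauss equation. For a closed connected $\Phi$-minimal surface, the Gauss--Bonnet theorem now gives
\begin{align}\label{GB}
\int_\Sigma|A|^2\leq C\big(|\Sigma|+\gamma(\Sigma)\big).
\end{align}

On a $\Phi$-minimal surface we denote the derivative of $H_\Phi$ in the direction $\varphi\nu$ by $-L\varphi$. The Jacobi operator $L$ represents the second variation, so it is formally self-adjoint and has the form $L\varphi=\Div(\Psi\nabla\varphi)+Q\varphi$ for a smooth function $Q$. The curvature hypothesis enters only through the next lemma.

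\begin{lem}\label{stab}
Suppose $\Ric_\Phi>0$. There is $\ep_1>0$ with the following property. Let $S$ be an immersed two-sided $\Phi$-minimal surface without boundary, not necessarily complete or connected. Suppose $S$ carries a smooth function $\varphi>0$ with $L\varphi\leq\ep_1\varphi$. Then every compactly supported Lipschitz function $\psi$ on $S$ satisfies
\begin{align}\label{poincare}
\int_S\psi^2\leq C\int_S|\nabla\psi|^2.
\end{align}
\end{lem}

\begin{proof}
Let $k>0$ be a lower bound for $\Ric_\Phi$ and put $\theta=\Phi(x,\nu)$. We first show that
\begin{align}\label{Ltheta}
L\theta\geq k.
\end{align}
Near a small embedded piece of $S$, let $\rho$ be the smooth solution of $\Phi(x,d\rho)=1$ which vanishes on the piece and increases in the direction $\nu$. It is obtained by the method of characteristics. The characteristics are unit speed $F$-geodesics with velocity $\xi=D\Phi(x,d\rho)$, and $\langle\xi,\nu\rangle=\theta>0$ on $S$.

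By Legendre duality, $\xi$ is the gradient of $\rho$ for the metric $g_\xi$, and it has unit length in that metric. Hence $\Div_g\xi$ is the weighted Laplacian of $\rho$ for the metric $g_\xi$ and the measure $dv_g$. The weighted Bochner formula for $g_\xi$ gives, as in \cite{OS14},
\begin{align*}
-\xi(\Div_g\xi)=|\nabla^2_{g_\xi}\rho|^2_{g_\xi}+\Ric_\Phi(\xi)\geq k.
\end{align*}
By \eqref{EL}, $\Div_g\xi$ is the quantity $H_\Phi$ of the level sets of $\rho$. These level sets leave $S$ with normal speed $\theta$. Since $H_\Phi$ vanishes on $S$, the left-hand side above equals $L\theta$ there. This proves \eqref{Ltheta}.

Choose $\ep_1$ so that $\ep_1\Phi\leq k/2$ on the unit cotangent bundle, and let $h=\varphi/\theta$. Then
\begin{align*}
\Div(\theta^2\Psi\nabla h)=\theta L\varphi-\varphi L\theta\leq-\frac k2\,\theta h.
\end{align*}
Multiplying by $\psi^2/h$, integrating by parts and completing the square, we obtain
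\begin{align*}
\frac k2\int_S\theta\psi^2\leq\int_S\theta^2\Big(\frac{2\psi}{h}\Psi(\nabla h,\nabla\psi)-\frac{\psi^2}{h^2}\Psi(\nabla h,\nabla h)\Big)\leq\int_S\theta^2\,\Psi(\nabla\psi,\nabla\psi),
\end{align*}
which implies \eqref{poincare}.
\end{proof}

\begin{rmk}
The last step is the familiar passage from a positive supersolution to a stability inequality; see Fischer-Colbrie and Schoen \cite{FS80}. We will also use the well-known principle that the distance between two nearby disjoint sheets is almost a Jacobi field; see for instance \cite{Whi87,MPR10}.
\end{rmk}

We now describe the proof of Theorem \ref{area}. Suppose $\Sigma$ has very large area while the average of $|A|^2$ stays bounded. After removing small intrinsic balls in which curvature concentrates, we are left with a region of bounded curvature. A logarithmic cut-off $\eta$ supported in this region equals one on most of $\Sigma$, and its Dirichlet energy is a small fraction of $|\Sigma|$ (Lemma \ref{cutoff}). If the region were almost stable, this would contradict \eqref{poincare}.

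Because the area is large, most points of the region lie very close to another sheet. However, that sheet may run into a removed ball of its own, so it does not provide a supersolution on the whole region. We therefore apply Lemma \ref{stab} on the surface formed by all \emph{pairs} of nearby points on a common transversal. There the distance between the two points is a globally defined approximate Jacobi field (Lemma \ref{pairs}).

The remaining difficulty is that the number of partners of a point is unbounded and may vary greatly over $\Sigma$. A plain integral over pairs could thus be dominated by the places where $|\nabla\eta|$ is large. To prevent this, we count the sheets lying between the two points of a pair, each with weight $\eta^2$, and cut off the pairs for which this count exceeds two. Every point then has partners of bounded total weight. The energy of the additional cut-off is in turn controlled by that of $\eta$.

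\section{Proofs of main results}

\subsection{Proof of Theorem \ref{area}}\label{S31}

We write $B_s(x)$ for an open intrinsic ball in $\Sigma$. We start with the standard curvature estimate under small total curvature (cf.\ \cite{CS85,Whi87}). We include the proof to make clear that no area bound is involved.

\begin{lem}\label{epsreg}
There is $\ep_0>0$ such that if $\Sigma$ is a closed $\Phi$-minimal surface, $0<s\leq1$ and $\int_{B_s(x)}|A|^2<\ep_0$, then $|A|(x)\leq2/s$.
\end{lem}

\begin{proof}
Let $x'$ maximise $(s-\dist_\Sigma(x,\cdot))|A|$ on the closure of $B_s(x)$, and suppose the maximum exceeds $2$. Put $\lambda=|A|(x')>2$. Then $B_{1/\lambda}(x')\subset B_s(x)$, and $|A|\leq2\lambda$ on this ball. After rescaling lengths by $\lambda$, a neighbourhood of $x'$ in this ball is a graph over a disc of fixed radius with bounded $C^2$ norm. Schauder estimates for \eqref{EL} bound its third derivatives on a smaller disc. Hence the rescaled curvature is at least $\frac12$ on a disc of fixed radius about $x'$. By scale invariance, $\int_{B_s(x)}|A|^2\geq c$. The lemma follows with $\ep_0=c$.
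\end{proof}

\begin{lem}\label{cutoff}
Let $\Sigma$ be a closed connected $\Phi$-minimal surface, let $0<r<e^{-1}$, and set $\Theta=|\Sigma|+\int_\Sigma|A|^2$. There is a finite set $P\subset\Sigma$, with intrinsic distance function $d$ ($d\equiv\infty$ if $P=\emptyset$), and a Lipschitz function $\eta:\Sigma\to[0,1]$ such that:
\begin{enumerate}
\item $|A|\leq16/r$ on $\{d\geq r/4\}$,
\item $\supp\eta\subset\{d\geq r\}$,
\item $\displaystyle\int_\Sigma\eta^2\geq|\Sigma|-Cr\Theta$ \ and \ $\displaystyle\int_\Sigma|\nabla\eta|^2\leq\frac{C\Theta}{|\log r|}$.
\end{enumerate}
\end{lem}

\begin{proof}
Among the points $x$ with $\int_{B_{r/8}(x)}|A|^2\geq\ep_0$, choose a maximal set $P$ with mutual distances at least $r/4$. The balls of radius $r/8$ about points of $P$ are disjoint, so $\#P\leq\Theta/\ep_0$. Maximality and Lemma \ref{epsreg} give the first assertion. If $P=\emptyset$ we take $\eta\equiv1$, so assume $P\neq\emptyset$.

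We estimate the area of $\{d\leq t\}$ in the manner of Fiala and Hartman \cite{Fia41,Har64}. For a unit tangent vector $\omega$ at a point of $P$, let $l(\omega)$ be the last time at which the geodesic with initial velocity $\omega$ realises the distance to $P$. These geodesic segments parametrise $\Sigma$ up to a null set. The area element is $J(s,\omega)\,ds\,d\omega$, where $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. With $K^-=\max\{-K,0\}$, it follows that
\begin{align*}
J(s,\omega)\leq s\Big(1+\int_0^{l(\omega)}K^-J\,ds'\Big)\qquad\text{for }0\leq s\leq l(\omega).
\end{align*}
Integrating, and using $K^-\leq C+|A|^2$, we get
\begin{align}\label{growth}
|\{d\leq t\}|\leq\frac{t^2}{2}\Big(2\pi\,\#P+\int_\Sigma K^-\Big)\leq C\Theta t^2\qquad\text{for all }t>0.
\end{align}

Let $\eta=0$ where $d\leq r$, let $\eta=1$ where $d\geq\sqrt r$, and let $\eta=2\log(d/r)/|\log r|$ in between. The lower bound for $\int\eta^2$ is \eqref{growth} with $t=\sqrt r$. Summing \eqref{growth} over dyadic values of $t$ gives
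\begin{align*}
\int_\Sigma|\nabla\eta|^2=\frac{4}{|\log r|^2}\int_{\{r<d<\sqrt r\}}\frac{1}{d^{2}}\leq\frac{C\Theta}{|\log r|}.
\end{align*}
This completes the proof.
\end{proof}

For the next two lemmas we fix $r\in(0,e^{-1})$ and sequences $\Phi_j$, $\Sigma_j$ as in Theorem \ref{area}. We discard finitely many terms so that the preceding results apply to every $\Phi_j$ with the same constants. Let $d_j$ and $\eta_j$ be given by Lemma \ref{cutoff}, and assume that the compact sets $G_j=\{d_j\geq r/2\}$ are non-empty. Note that
\begin{align}\label{bounded}
|A|\leq16/r\quad\text{on }B_{r/4}(x),\qquad\text{for every }x\in G_j.
\end{align}
We first find a single family of curves transverse to all of the $G_j$.

\begin{lem}\label{field}
After passing to a subsequence, there are an open set $U\subset N$, a compact set $Z\subset U$ containing every $G_j$, and a smooth line field $\ell$ on $U$ which makes an angle of at most $\pi/3$ with the normal line of $\Sigma_j$ at each point of $G_j$.
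\end{lem}

\begin{proof}
Along a subsequence, the sets $\{(x,T_x\Sigma_j):x\in G_j\}$ converge in the Hausdorff sense to a compact subset $\mathcal{G}$ of the bundle of two-planes. Suppose $\mathcal{G}$ contained two different planes at the same point. By \eqref{bounded}, a subsequence of the $\Sigma_j$ would contain two discs of fixed size converging in $C^1$ to discs which cross transversally at their centres. This is impossible, since the $\Sigma_j$ are embedded.

Therefore $\mathcal{G}$ is the graph of a continuous plane field over a compact set $G\subset N$. Orthogonal projection onto the normal line is a continuous field of symmetric endomorphisms over $G$. Extend it continuously to $N$ and approximate it uniformly by a smooth symmetric field. On a neighbourhood $U$ of $G$ the largest eigenvalue of the approximation is simple, and we let $\ell$ be its eigenspace. We may arrange that $\ell$ is within angle $\pi/4$ of the normal line on $G$. The conclusion then holds for all large $j$, with $Z$ any compact neighbourhood of $G$ in $U$.
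\end{proof}

To keep track of orientations, let $\widehat U=\{(x,e):x\in U,\ e\in\ell_x,\ |e|=1\}$. This is a double cover of $U$, to which we lift $g$ and $\Phi_j$. It carries the tautological unit vector field $E(x,e)=e$. The flow $\sigma_t$ of $E$ is defined for a uniform time on the compact preimage $\widehat Z$ of $Z$.

Let $O_j\subset\widehat Z$ consist of the points $(x,e)$ with $x\in\Sigma_j$, $d_j(x)>r/2$ and $\langle e,\nu\rangle>0$. If $\Sigma_j$ is one-sided, in which case $\Phi_j$ is even, we admit both choices of $\nu$. Then $O_j$ is an embedded two-sided $\Phi_j$-minimal surface in $\widehat U$, and its normal satisfies $\langle E,\nu\rangle\geq\frac12$. It covers $\{d_j>r/2\}$ once or twice. The lift of $\eta_j$, denoted by the same symbol, has compact support in $O_j$.

For small $\delta>0$ we define the \emph{surface of pairs}
\begin{align*}
S_j=\{(p,w)\in O_j\times(0,2\delta):\sigma_w(p)\in O_j\},
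\end{align*}
and we write $q=\sigma_w(p)$. By transversality, $S_j$ is a smooth surface, and both $p$ and $q$ are local diffeomorphisms from $S_j$ to $O_j$. We regard $S_j$ as an immersed $\Phi_j$-minimal surface by means of $p$. In particular, its metric, normal and Jacobi operator are pulled back by $p$.

\begin{lem}\label{pairs}
There are $\delta_0\in(0,1)$ and $\Lambda<\infty$, depending on $r$ and $\ell$ but not on $j$, such that the following hold on $S_j$ whenever $\delta\leq\delta_0$:
\begin{enumerate}
\item the differential of $q:S_j\to O_j$ and its inverse have norm at most $2$,
\item $|\nabla\log w|\leq\Lambda$,
\item the positive function $\varphi=w\langle E,\nu\rangle$ satisfies $L\varphi\leq\ep_1\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $C'$ denotes constants which may depend on $r$ and $\ell$, but not on $j$ or $\delta$. Cover $\widehat Z$ by finitely many charts $(y,t)\in\mathbb{R}^2\times\mathbb{R}$ which project injectively to $N$ and in which $E=\partial_t$. Fix a point of $S_j$. If $\delta_0$ is small, the arc from $p$ to $q$ lies in one of these charts, at a definite distance from its boundary. Let $y_0$ be the $y$-coordinate of this arc.

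By \eqref{bounded} and the bound $\langle E,\nu\rangle\geq\frac12$, the surface $\Sigma_j$ contains graphs $t=u(y)$ and $t=v(y)$ through $p$ and $q$ respectively. They are defined on a disc $D$ of radius $1/C'$ about $y_0$ and are bounded in $C^2$. Both are oriented by increasing $t$, so $u$ and $v$ solve the same quasilinear equation. After shrinking $D$, Schauder estimates bound them in $C^4(D)$ by $C'$.

Since $\Sigma_j$ is embedded, the set $\{u=v\}$ is open and closed in $D$. It does not contain $y_0$, so $v-u>0$ on $D$. Near the chosen point of $S_j$, the function $w$ is exactly $v-u$. Subtracting the two equations shows that $v-u$ solves a homogeneous linear uniformly elliptic equation whose coefficients are bounded in $C^1$. The Harnack inequality and Schauder estimates give
\begin{align}\label{harnack}
\|v-u\|_{C^2(\frac12D)}\leq C'w(y_0)\leq 2C'\delta.
\end{align}
This proves the second assertion. It also shows that the metrics induced on $\frac12D$ by the two graphs differ by at most $C'\delta$, which proves the first.

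Finally, since $H_{\Phi_j}$ vanishes on the graph of $u$, its linearisation in the direction $w\partial_t$ is $-L(w\langle\partial_t,\nu\rangle)=-L\varphi$. It also vanishes on the graph of $v$. Taylor's formula and \eqref{harnack} therefore give, at $y_0$,
\begin{align*}
|L\varphi|\leq C'\|v-u\|^2_{C^2(\frac12D)}\leq C'w^2\leq C'\delta\varphi.
\end{align*}
The third assertion follows once $\delta_0$ is small enough.
\end{proof}

We can now construct the test function described in Section \ref{S2}.

\begin{proof}[Proof of Theorem \ref{area}]
By \eqref{GB}, the second limit in \eqref{ratio} follows from the first. It implies \eqref{areabound}, because a sequence with $|\Sigma_j|>\ep\gamma(\Sigma_j)+j$ would violate it. So suppose that the first limit fails. Along a subsequence we then have
\begin{align}\label{contra}
|\Sigma_j|+\int_{\Sigma_j}|A|^2\leq M|\Sigma_j|
\end{align}
for some constant $M$. Fix $r\in(0,e^{-1})$ so small that Lemma \ref{cutoff} gives $\int\eta_j^2>0$; it will be restricted further at the end. The sets $G_j$ are then non-empty, and Lemmas \ref{field} and \ref{pairs} apply. Fix $\delta\leq\delta_0$. We write $\eta=\eta_j$, and we stress that the constants $C$ below are independent of $r$, $\ell$, $\delta$ and $j$.

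\medskip
\noindent\emph{Step 1: the test function.} For $(p,w)\in S_j$ let
\begin{align*}
R(p,w)=\sum_{\substack{0<s<w\\ \sigma_s(p)\in O_j}}\eta(\sigma_s(p))^2.
\end{align*}
The arc from $p$ to $q$ meets the compact set $\supp\eta$ in finitely many points, and it crosses $O_j$ transversally. As $(p,w)$ varies slightly, these points and the two endpoints move smoothly on $O_j$ and keep their order. No other intersections with $\supp\eta$ can appear. Hence $R$ is locally Lipschitz on $S_j$.

Let $\alpha(R)$ equal $1$ for $R\leq1$ and $0$ for $R\geq2$, and be affine in between. Let $\beta(w)$ equal $1$ for $w\leq\delta^2$ and $0$ for $w\geq\delta$, and be affine in $\log w$ in between. Define
\begin{align*}
\psi=\eta(p)\,\eta(q)\,\alpha(R)\,\beta(w).
\end{align*}
For fixed $j$, embeddedness and transversality bound $w$ away from zero when $p\in\supp\eta$. Thus $\psi$ has compact support in $S_j$. By Lemmas \ref{stab} and \ref{pairs},
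\begin{align}\label{main}
\int_{S_j}\psi^2\leq C\int_{S_j}|\nabla\psi|^2.
\end{align}

\medskip
\noindent\emph{Step 2: an upper bound for the energy.} Fix $p\in O_j$, and consider the points of $S_j$ above $p$ with $R\leq2$ and $\eta(q)>0$. The one with the largest $w$ has $\eta(q)^2\leq1$, and the weights $\eta(q)^2$ of all the others add up to its value of $R$. The same reasoning applies with $q$ fixed. Therefore
\begin{align}\label{count}
\sum_{p\text{ fixed},\ R\leq2}\eta(q)^2\leq3,\qquad\sum_{q\text{ fixed},\ R\leq2}\eta(p)^2\leq3.
\end{align}
If an arc with $R\leq2$ passes through $z\in O_j$, then its two subarcs, from $p$ to $z$ and from $z$ to $q$, also have $R\leq2$. Hence, for each fixed $z$,
\begin{align}\label{count2}
\sum_{z\text{ between }p\text{ and }q,\ R\leq2}\eta(p)^2\eta(q)^2\leq9.
\end{align}

By the product rule, $\int_{S_j}|\nabla\psi|^2\leq4(I_1+I_2+I_3+I_4)$, where
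\begin{align*}
I_1&=\int_{\{R\leq2\}}\eta(q)^2|\nabla(\eta\circ p)|^2,&I_2&=\int_{\{R\leq2\}}\eta(p)^2|\nabla(\eta\circ q)|^2,\\
I_3&=\int_{\{R\leq2\}}\eta(p)^2\eta(q)^2|\nabla R|^2,&I_4&=\int_{\{R\leq2\}}\eta(p)^2\eta(q)^2\frac{|\nabla\log w|^2}{|\log\delta|^2}.
\end{align*}
The area formula for the map $p$, together with \eqref{count} and Lemma \ref{pairs}, gives
\begin{align*}
I_1\leq3\int_{O_j}|\nabla\eta|^2,\qquad I_4\leq\frac{3\Lambda^2|O_j|}{|\log\delta|^2}.
\end{align*}
The map $q$ changes squared gradients and area elements by a factor of at most $4$ each. So the area formula for $q$ gives $I_2\leq48\int_{O_j}|\nabla\eta|^2$.

For $I_3$, observe that each intermediate point $z=\sigma_s(p)$ is the second point of the pair $(p,s)\in S_j$. The first assertion of Lemma \ref{pairs} thus applies to the local map $p\mapsto z$. By the Cauchy--Schwarz inequality, almost everywhere on $\{R\leq2\}$ we have
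\begin{align*}
|\nabla R|^2\leq\Big(4\sum_z\eta(z)|\nabla\eta|(z)\Big)^2\leq16R\sum_z|\nabla\eta|^2(z)\leq32\sum_z|\nabla\eta|^2(z).
\end{align*}
This bounds $I_3$ by an integral over the surface of triples $(p,z,q)$. The projection of that surface to $z\in O_j$ is a local diffeomorphism which changes the area element by a factor of at most $4$. The area formula and \eqref{count2} yield $I_3\leq32\cdot4\cdot9\int_{O_j}|\nabla\eta|^2$.

Since $O_j$ covers its image in $\Sigma_j$ at most twice, we conclude that
\begin{align}\label{upper}
\int_{S_j}|\nabla\psi|^2\leq C\int_{\Sigma_j}|\nabla\eta|^2+\frac{C\Lambda^2|\Sigma_j|}{|\log\delta|^2}.
\end{align}

\medskip
\noindent\emph{Step 3: a lower bound for the mass.} For $p\in O_j$, let $m(p)$ be the sum of $\eta(q)^2$ over the points $(p,w)\in S_j$ with $w\leq\delta^2$. Suppose $m(p)\geq1$. List those with $\eta(q)>0$ in order of increasing $w$, and stop as soon as their weights add up to at least $1$. Each listed point has $R<1$, so $\alpha=\beta=1$ there. It follows that
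\begin{align*}
\int_{S_j}\psi^2\geq\int_{O_j\cap\{m\geq1\}}\eta^2.
\end{align*}

To estimate the remaining set, cover $\widehat Z$ by finitely many relatively compact flow boxes $D_i\times(0,\delta^2)$ for $E$, chosen independently of $j$. On any segment $\{y\}\times(0,\delta^2)$ of such a box,
\begin{align*}
\sum_{p\in O_j\cap\{m<1\}}\eta(p)^2\leq2.
\end{align*}
Indeed, if $p_0$ is the lowest point contributing to the sum, then all the other terms are counted in $m(p_0)<1$. Since $\langle E,\nu\rangle\geq\frac12$, the projection of $O_j$ to $D_i$ has Jacobian bounded below independently of $j$. The area formula now gives $\int_{O_j\cap\{m<1\}}\eta^2\leq B$, where $B$ depends on the boxes but not on $j$. Hence
\begin{align}\label{lower}
\int_{S_j}\psi^2\geq\int_{\Sigma_j}\eta^2-B.
\end{align}

\medskip
\noindent\emph{Step 4: conclusion.} Insert \eqref{upper} and \eqref{lower} into \eqref{main}, use Lemma \ref{cutoff} with \eqref{contra}, and divide by $|\Sigma_j|$. We obtain
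\begin{align*}
1-CMr-\frac{B}{|\Sigma_j|}\leq\frac{CM}{|\log r|}+\frac{C\Lambda^2}{|\log\delta|^2}.
\end{align*}
Let $j\to\infty$ and then $\delta\to0$. As $\Lambda$ is independent of $\delta$, this leaves
\begin{align*}
1\leq CM\Big(r+\frac1{|\log r|}\Big).
\end{align*}
Neither $C$ nor $M$ depends on $r$, so this is false if $r$ was chosen small enough. The contradiction proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{compact} and Corollary \ref{round}}\label{S32}

With the area bound in hand, the remaining argument follows the ideas of \cite{CS85,Whi87}. We give the details because the integrand varies along the sequence. We need White's removable singularity theorem, which underlies the smoothness of the limit in Theorem \ref{Wh}.

\begin{known}[\cite{Whi87}]\label{remove}
Let $\Phi$ be an even elliptic integrand and let $W\subset N$ be an open ball centred at $x$. Let $\Sigma$ be a $\Phi$-minimal surface, properly embedded in $W\setminus\{x\}$, with finite area, with $\int_\Sigma|A|^2<\infty$, and with $x$ in its closure. Then $\Sigma\cup\{x\}$ is a smooth embedded surface.
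\end{known}

Evenness is also used below through the strong maximum principle. For an even integrand the equation of a graph does not depend on its orientation. Two $\Phi$-minimal sheets which touch from one side therefore coincide near the point of contact.

\begin{proof}[Proof of Theorem \ref{compact}]
By Theorem \ref{area} the areas $|\Sigma_j|$ are bounded, and by \eqref{GB} so are the integrals $\int_{\Sigma_j}|A|^2$. We pass to subsequences without further comment.

\medskip
\noindent\emph{Step 1: the limit surface.} The measures $|A|^2dS_g$ on $\Sigma_j$ converge weakly to a finite measure on $N$. Let $X$ be the finite set of its atoms of mass at least $\ep_0$. Intrinsic balls are contained in extrinsic balls of the same radius, so Lemma \ref{epsreg} bounds the curvature of $\Sigma_j$ locally uniformly in $N\setminus X$. In view of the area bound, near each point of $N\setminus X$ the surface $\Sigma_j$ consists of a bounded number of disjoint graphs with uniform estimates of every order. Their limits are disjoint or equal by the maximum principle. Thus $\Sigma_j$ converges smoothly in $N\setminus X$, with finite multiplicity, to a properly embedded $\Phi$-minimal surface $\Sigma^0$ with finite area and finite total curvature.

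By \eqref{EL}, all sufficiently small geodesic spheres have $H_{\Phi_j}>0$ with respect to the outward normal. The maximum principle then bounds the extrinsic diameter of $\Sigma_j$ from below. Consequently, the Hausdorff limit $\Sigma$ of the $\Sigma_j$ is connected and is not a single point. Since $\Sigma\setminus X=\Sigma^0$, it is the closure of $\Sigma^0$. Theorem \ref{remove} shows that $\Sigma$ is a smooth closed connected embedded $\Phi$-minimal surface. As $\Sigma\setminus X$ is connected, the multiplicity is a constant $n\geq1$.

\medskip
\noindent\emph{Step 2: the multiplicity is one.} Suppose $n\geq2$. Let $\widetilde\Sigma$ be a component of the unit normal bundle of $\Sigma$, and let $\widetilde X\subset\widetilde\Sigma$ be the preimage of $X$. Over any compact subset of $\widetilde\Sigma\setminus\widetilde X$, and for large $j$, the surface $\Sigma_j$ is given by ordered normal graphs $u_j^1<\dots<u_j^n$ which tend smoothly to zero. The positive function $u_j^n-u_j^1$ solves a linear equation whose coefficients converge to those of $L$. Normalise it to equal $1$ at a fixed point. The Harnack inequality and Schauder estimates then produce a limit $\varphi>0$ with $L\varphi=0$ on $\widetilde\Sigma\setminus\widetilde X$.

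By Lemma \ref{stab}, the inequality \eqref{poincare} holds on $\widetilde\Sigma\setminus\widetilde X$. But a finite subset of a closed surface has zero capacity, so there are admissible functions $\psi$ converging to $1$ in $W^{1,2}(\widetilde\Sigma)$. This gives $|\widetilde\Sigma|=0$, which is absurd. Hence $n=1$.

\medskip
\noindent\emph{Step 3: smooth convergence across $X$.} Let $x\in X$, and choose coordinates $(y,t)$ centred at $x$ in which $\Sigma=\{t=0\}$. Take a closed disc $D$ about $y=0$ which contains no other point of $X$, and which is so small that $-L$ has positive first Dirichlet eigenvalue on $D$. By Step 2, near $\partial D\times\{0\}$ the surface $\Sigma_j$ is a single graph, whose values $f_j$ on $\partial D$ tend smoothly to zero.

The implicit function theorem provides $\tau>0$ and, for large $j$ and $|s|\leq\tau$, $\Phi_j$-minimal graphs $v_{j,s}$ over $D$ with boundary values $f_j+s$. They depend in a $C^1$ manner on $s$, on the boundary values and on the integrand, and $v_{j,0}\to0$ in $C^{2,1/2}(D)$. The solution of the linearised equation on $\Sigma$ with boundary value $1$ is positive, by our choice of $D$. After decreasing $\tau$, the derivatives $\partial_sv_{j,s}$ are therefore bounded below by a positive constant for large $j$. So these graphs foliate a region containing $D\times[-\tau',\tau']$, with $\tau'>0$ independent of $j$.

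Consider $s$ as a function on the compact set $T_j=\Sigma_j\cap(D\times[-\tau',\tau'])$. By Hausdorff convergence, $T_j$ does not meet $\{|t|=\tau'\}$ for large $j$. Its boundary is the graph of $f_j$, on which $s=0$. Suppose $s$ had a positive maximum or a negative minimum on $T_j$. By the strong maximum principle, $T_j$ would contain the whole corresponding leaf, including its boundary. This is impossible, and so $T_j$ is the graph of $v_{j,0}$. Interior Schauder estimates show that $v_{j,0}\to0$ smoothly near $y=0$. Thus $\Sigma_j\to\Sigma$ smoothly everywhere, with multiplicity one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{round}]
Otherwise there are even integrands $\Phi_j$ converging to the area integrand, and embedded $\Phi_j$-minimal spheres or tori $\Sigma_j\notin\mathcal{V}$. By Theorem \ref{compact}, a subsequence converges smoothly, with multiplicity one, to an embedded minimal sphere or torus in $\mathbb{S}^3$. A minimal sphere in $\mathbb{S}^3$ is an equator \cite{Alm66}, and an embedded minimal torus is congruent to the Clifford torus \cite{Bre13}. Hence $\Sigma_j\in\mathcal{V}$ for some large $j$, a contradiction.
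\end{proof}

\end{document}
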